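\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\p{\partial}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\D{\mathfrak{D}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\RR{\mathcal{R}}
\def\T{\mathcal{T}}
\def\V{\mathcal{V}}
\def\dv{\operatorname{div}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title[The $N$-body problem for gaseous stars]
{Multi-star solutions and the point-mass limit for the free-boundary
3D Euler--Poisson equations in physical vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct classical solutions of the three-dimensional Euler--Poisson
equations made of $N$ non-expanding stars with moving physical vacuum
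boundaries, for the pressure laws $p=C\rho^2$ and $p=C\rho^{3/2}$. Every
hyperbolic motion of Newton's $N$-body problem is followed for all large times
by such a solution. Every collision-free motion on a bounded time interval is
followed, with error $O(\varepsilon^5)$, by stars of radius $O(\varepsilon)$.
We also justify the classical tidal correction to Newton's equations.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{The Euler--Poisson equations in Eulerian variables}
Suppose that a self-gravitating gas fills a region $\Omega(t)\subset\R^3$ with
$N$ bounded components, the stars, and let $\Gamma(t)=\p\Omega(t)$. Its density
$\rho$, velocity $u$ and gravitational potential $\Phi=-|x|^{-1}*\rho$ obey
\begin{subequations}\label{EP}
\begin{alignat}{2}
\rho(u_t+u\cdot\nabla u)+\nabla p+\rho\nabla\Phi&=0
 &&\quad\text{in }\Omega(t),\\
\rho_t+\dv(\rho u)&=0&&\quad\text{in }\Omega(t),\\
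\rho&=0&&\quad\text{on }\Gamma(t),
\end{alignat}
\end{subequations}
and $\Gamma(t)$ is carried by $u$. Throughout the paper
\begin{equation}\label{eos}
p=\frac{\rho^\gamma}{\alpha+1},\qquad \gamma=1+\frac1\alpha,\qquad
\alpha\in\{1,2\}.
\end{equation}
The constant is normalized so that the enthalpy is $h=\rho^{1/\alpha}$.

Celestial mechanics replaces each star by a point. This is exact for spherical
bodies, but a fluid body is deformed by its neighbors. To derive the $N$-body
problem from \eqref{EP}, one has to show that the stars remain regular and
nearly spherical on the orbital time scale. That scale is much longer than the
time in which sound crosses a star, and sound waves in a star are neither
damped nor dispersed. This is the Newtonian form of the \emph{problem of
motion}; see \cite{Da}.

\subsection{Physical vacuum and the Lane--Emden stars}
Fix masses $M_1,\dots,M_N>0$. For each $j$ there are a ball
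$\Omega_j=\{|X|<R_j\}$ and a radial function $w\in C^\infty(\overline\Omega_j)$
such that
\begin{equation}\label{LE}
\Delta w=-4\pi w^\alpha,\quad w(R_j)=0,\quad w'<0\ \text{ on }(0,R_j],\quad
\int_{\Omega_j}w^\alpha\,dX=M_j;
\end{equation}
see \cite{Ch}. The density $\rho_0=w^\alpha$ is an equilibrium: if $\Phi_0$ is
its potential, then $w+\Phi_0$ is constant in $\Omega_j$. The inequality
$w'(R_j)<0$ is the \emph{physical vacuum} condition. It makes the acoustic
equations degenerate at the surface.

\subsection{Lagrangian variables on the reference balls}
Let $\Omega$ be the disjoint union of the $\Omega_j$, so that a function on
$\Omega$ is an $N$-tuple. We describe star $j$ by a map
$\eta_j(t):\overline\Omega_j\to\R^3$ and set
\[
J=\det D\eta,\qquad g=D\eta^TD\eta,\qquad
\rho\circ\eta=\rho_0J^{-1},\qquad u\circ\eta=\eta_t .
\]
Then \eqref{EP} becomes
\begin{equation}\label{lag}
\F(\eta):=\eta_{tt}+(D\eta)^{-T}\nabla\big(wJ^{-1/\alpha}+\Phi\circ\eta\big)=0,
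\qquad \Phi(x)=-\int_\Omega\frac{\rho_0(Y)\,dY}{|x-\eta(Y)|}.
\end{equation}
The physical vacuum condition holds as long as $D\eta$ is close to $I$. The
center of mass of star $j$ is $c_j=M_j^{-1}\int_{\Omega_j}\rho_0\eta_j\,dX$.

\subsection{Point-mass motions and tides}
Let $G(x)=x/|x|^3$ and $V(q)=-\sum_{j<l}M_jM_l/|q_j-q_l|$. Newton's equations are
\begin{equation}\label{newton}
M_jq_j''=-\nabla_{q_j}V(q)=-\sum_{l\ne j}M_jM_l\,G(q_j-q_l).
\end{equation}
We write their linearization along $q(t)$ as $z''=\mathsf H(t)z$, and measure
$\mathsf H$ in the operator norm associated with $\sum M_j|z_j|^2$. Fix
$\beta\in[\frac23,1]$ and $C_0\geq1$. Let $I=[T_0,T_1]$ with $T_1\ge2T_0$, or
$I=[T_0,\infty)$. A solution of \eqref{newton} on $I$ is \emph{admissible} if,
for $j\neq l$,
\begin{equation}\label{adm}
|q_j-q_l|\ge\frac{t^\beta}{C_0},\qquad
|q_j'-q_l'|\le\frac{C_0}{t}|q_j-q_l|,\qquad
\int_I t\,\big(\|\mathsf H\|-t^{-2}\big)_+dt\le C_0 .
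\end{equation}

The tidal field at star $j$ is the trace-free symmetric matrix
$\E_j(q)=\sum_{l\ne j}M_l\,DG(q_j-q_l)$. A static field $\E$ displaces the
star, to first order, by a smooth vector field $\tau_j[\E]$, the
\emph{equilibrium tide}, and induces a quadrupole moment $-\lambda_j\E$. Both
$\tau_j$ and the constant $\lambda_j>0$ are defined in
Section~\ref{sec_tide}. In astronomical notation
$\lambda_j=\frac23k_2R_j^5$, where $k_2$ is the apsidal-motion constant.

\subsection{Main Result}
\begin{theorem}\label{main}
Assume \eqref{eos}. Fix the masses, $\beta$, $C_0$, and an integer $k\ge3$.
There are constants $T_*$, $C$, $K$ with the following property. For every
admissible motion $q$ with $T_0\ge T_*$, equation \eqref{lag} has a solution
$\eta\in C^k(I\times\overline\Omega)$ such that the $\eta_j(t)$ are
diffeomorphisms onto disjoint sets and, for $t\in I$ and $0\le a\le k$,
\begin{align}
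|\p_t^a(c_j-q_j)|&\le Ct^{2-7\beta-a},\label{est1}\\
\big\|\p_t^a\big(\eta_j-c_j-X-\tau_j[\E_j(q)]\big)\big\|_{C^k(\overline\Omega_j)}
&\le Ct^{-4\beta-a}.\label{est2}
\end{align}
The centers of mass satisfy
\begin{equation}\label{law}
M_jc_j''=-\nabla_{c_j}\Big(V(c)-\frac14\sum_l\lambda_l|\E_l(c)|^2\Big)
+O(t^{-8\beta}).
\end{equation}
If $I$ is bounded, there is a ball of radius $T_1^{-K}$ in
$H^K(\Omega)\times H^K(\Omega)$ every point of which is the value
$(\eta,\eta_t)(T_1)$ of such a solution.
\end{theorem}

A motion is \emph{hyperbolic} if the velocities $q_j'$ have distinct limits as
$t\to\infty$. These limits can be prescribed freely \cite{Cz}.

\begin{corollary}[Multi-star solutions]\label{cor1}
For every hyperbolic motion $q$ and every $k\geq 3$, the system \eqref{EP} has
a solution on some interval $[T_0,\infty)$ with a $C^k$ flow map and with
\[
\Big\|\rho(t)-\sum_j\rho_{0,j}(\cdot-q_j(t))\Big\|_{L^\infty(\R^3)}=O(t^{-3}),
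\qquad |c_j(t)-q_j(t)|=O(t^{-5}),
\]
where $\rho_{0,j}$ is the $j$th equilibrium density, extended by zero. The same
holds for parabolic two-body motions, with the rates $t^{-2}$ and $t^{-8/3}$.
\end{corollary}

\begin{corollary}[Point-mass limit]\label{cor2}
Let $y$ be any collision-free solution of \eqref{newton} on $[0,T]$. Consider
\eqref{EP} with the pressure multiplied by $\varepsilon^{3\gamma-4}$, so that
the equilibrium of mass $M_j$ has radius $\varepsilon R_j$. For small
$\varepsilon$ there is a nonempty open set of Lagrangian initial data, each of
which launches a classical solution on the whole of $[0,T]$. These solutions
consist of $N$ stars of masses $M_j$ and diameters $O(\varepsilon)$, and
\[
|c_j-y_j|=O(\varepsilon^5),\qquad
M_jc_j''=-\nabla_{c_j}\Big(V(c)-\frac{\varepsilon^5}4\sum_l\lambda_l|\E_l(c)|^2\Big)
+O(\varepsilon^6).
\]
\end{corollary}

\subsection{History of prior results}
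A priori estimates for the 3D physical vacuum problem were found by Coutand,
Lindblad and Shkoller \cite{CLS}. Local well-posedness is due to Coutand and
Shkoller \cite{CS} and to Jang and Masmoudi \cite{JM}; Ifrim and Tataru
\cite{IT} lowered the regularity, and Gu and Lei \cite{GL} and Luo, Xin and
Zeng \cite{LXZ} included self-gravitation. In the setting of
Corollary~\ref{cor2}, local theory reaches only the acoustic time
$\varepsilon^{3/2}$. Rein's stability theorem \cite{Re} for a single star
assumes that the solution exists. Makino \cite{Ma} constructed small radial
oscillations of a single star on bounded time intervals.

The global solutions that we know of in the literature are of two kinds. Some
are relative equilibria, such as McCann's circular binaries \cite{Mc}. In the
others the gas spreads out, as in the work of Had\v zi\'c and Jang \cite{HJ}.
The closest result for several gaseous bodies is that of Parmeshwar \cite{Pa},
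whose $N$ stars all expand, so that their densities tend to zero. For two
\emph{incompressible} bodies, Miao and Shahshahani \cite{MS} followed a fly-by
up to the first closest approach.

For the semilinear Hartree equation, the point-particle limit was studied by
Fr\"ohlich, Tsai and Yau \cite{FTY}, and Krieger, Martel and Rapha\"el
\cite{KMR} built two-soliton solutions along hyperbolic and parabolic orbits.
The tidal term in \eqref{law} is the classical one behind the theory of apsidal
motion \cite{St}. To our knowledge, neither multi-star solutions with
non-expanding stars nor the point-mass limit had been obtained for \eqref{EP},
for any equation of state.

\subsection{The method and its scope}
The central idea comes from \cite{CLS}. In Lagrangian variables the density is
a fixed degenerate weight. Energy estimates are performed on derivatives that
commute with this weight, and the vorticity is controlled separately. The
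equation itself then returns one space derivative for every two time
derivatives. This suits the present problem because time derivatives also
commute with the operator of a star at rest. Every commutator therefore carries
a tidal coefficient, which is small and slowly varying, and the estimates lose
only a fixed power of $t$.

We combine this with three other known ideas. Solving backward from an accurate
approximate solution is the strategy of \cite{KMR}, and of \cite{MRT} for water
waves. Writing the linearized displacement in the Lagrangian frame is
Lindblad's device \cite{Li}. The solution is produced by Moser's iteration
\cite{Mo}, versions of which were used for free boundaries in \cite{Li,Ma}. No
local existence theorem for \eqref{EP} is needed.

The restriction \eqref{eos} has two sources. Linear stability requires
$\alpha<3$, and $w$ is smooth up to the surface only for integer $\alpha$. We do
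not treat other exponents. We also make no claim about bound orbits over
infinite time, or about the stability of the solutions in
Corollary~\ref{cor1}.

\section{Notation and Weighted Spaces}

\subsection{Norms and constants}
We write $\|\cdot\|_b$ for the norm of $H^b(\Omega)$, and
\[
\langle W,Z\rangle_\rho=\int_\Omega w^\alpha\,W\cdot Z\,dX,\qquad
(f,f')_*=\int_\Omega w^{\alpha-1}ff'\,dX,
\]
with norms $\|\cdot\|_\rho$ and $\|\cdot\|_*$. The first defines the space
$L^2_\rho$. The \emph{mean} $\overline W$ equals
$M_j^{-1}\int_{\Omega_j}\rho_0W$ on $\Omega_j$.

Constants implied by $\lesssim$ may depend on the number of derivatives, but
not on $T_0$, $T_1$ or the admissible motion. Only finitely many derivatives
are used, and $T_0$ is taken large in terms of their number. Until
Section~\ref{sec_end} we assume $T_1<\infty$.

\subsection{The weighted embedding and the weighted divergence}
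Let $\Omega'$ be the union of the balls $\{|X|<R_j/2\}$. Since $\alpha\le2$,
Hardy's inequality in the radial variable gives
\begin{equation}\label{hardy}
\|f\|_0\lesssim\|\nabla f\|_\rho+\|f\|_{L^2(\Omega')}.
\end{equation}
With Poincar\'e's inequality on $\Omega'$, this yields
$\|f-c\|_0\lesssim\|\nabla f\|_\rho$ for a suitable locally constant $c$.
Hence the gradients form a closed subspace of $L^2_\rho$. Let $\PP$ be the
orthogonal projection onto its complement. Constant fields are gradients, so
$\PP W$ has mean zero. Set
\[
\D W=w\dv W+\alpha\nabla w\cdot W=w^{1-\alpha}\dv(\rho_0W),
\]
and let $\V$ be the completion of $C^\infty(\overline\Omega;\R^3)$ in the norm
$\|W\|_\rho+\|\D W\|_*$. For $W\in\V$ and $\nabla f\in L^2_\rho$,
\begin{equation}\label{ibp}
\langle\nabla f,W\rangle_\rho=-(f,\D W)_* .
\end{equation}

\subsection{An absorption principle}\label{sec_abs}
Suppose that a linear operator satisfies
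$\|Sf\|_b\le\frac12\|f\|_b+C\sum_{b'<b}\|f\|_{b'}$ for all integers
$0\le b\le b_0$, where $C$ may be large. Then $S$ is a contraction for the norm
$\sum_{b\le b_0}\delta^b\|f\|_b$ if $\delta$ is small, so $I+S$ is invertible
on $H^{b_0}$. We use this principle, for several scales of norms, to know that a
quantity is finite before absorbing it.

\section{The linearized equations}

\subsection{The field of a deformed star}
Consider one star, and put $\zeta=\eta_j-q_j$. We extend $\zeta-X$ to a
compactly supported function on $\R^3$ by a fixed linear extension operator.
When $\zeta-X$ is small, the extended $\zeta$ is a diffeomorphism of $\R^3$.

For $Z\in L^2(\R^3;\R^3)$ define $\RR Z=\nabla f\in L^2$ by
$\dv(Jg^{-1}\nabla f)=\dv Z$. For $\zeta=X$ this operator is
$\T=\nabla\Delta^{-1}\dv$. Let $\mathcal H^b$ be the space of fields that are
$H^b$ on each side of $\p\Omega_j$. By regularity for the transmission problem
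for the Laplacian \cite[Chapter 4]{McL}, $\T$ is bounded on $\mathcal H^b$ for
every integer $b\ge0$. Moreover
\begin{equation}\label{res}
\RR=\T-\T(Jg^{-1}-I)\RR,\qquad \delta\RR=-\RR\,\delta(Jg^{-1})\,\RR ,
\end{equation}
where $\delta$ is any variation or a time derivative.

The potential of star $j$, composed with $\eta_j$, solves
$\dv(Jg^{-1}\nabla f)=4\pi\rho_0=\Delta\Phi_0$. Its gradient is therefore
$\RR\nabla\Phi_0$, and $\nabla\Phi_0\in\mathcal H^b$ for all $b$. Thus
\begin{equation}\label{split}
\F_j(\eta)=\p_t^2\eta_j+\mathcal N(\zeta)
+\sum_{l\ne j}\int_{\Omega_l}\rho_0(Y)\,G\big(\eta_j(X)-\eta_l(Y)\big)\,dY,
\end{equation}
where $\mathcal N(\zeta)=(D\zeta)^{-T}\big[\nabla(wJ^{-1/\alpha})+\RR\nabla\Phi_0\big]$.
By \eqref{res}, $\mathcal N$ is a smooth map from a neighborhood of the identity
in $H^{b+2}$ to $H^b$, for $b\ge2$. It is invariant under translations and
vanishes at the identity. It also has mean zero, because pressure and
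self-attraction exert no net force.

\subsection{Linearization in the Lagrangian frame}
Write a variation of $\eta$ as $\delta\eta=D\eta\,W$. The Eulerian density
varies by $-\dv(\rho\,\delta\eta\circ\eta^{-1})$. There is no surface term,
since $\rho$ vanishes on $\Gamma$. By the Piola identity,
$\delta\rho\circ\eta=-J^{-1}\dv(\rho_0W)$. Hence
$\delta h\circ\eta=-\kappa\D W$, with $\kappa=\alpha^{-1}J^{-1/\alpha}$.
Likewise $\nabla(\delta\Phi\circ\eta)=-\G W$, where
\[
(\G W)_j=4\pi\RR(\rho_0W_j)+\sum_{l\ne j}\nabla_X\!\int_{\Omega_l}\rho_0\,
G\big(\eta_j(X)-\eta_l(Y)\big)\cdot(D\eta_lW_l)(Y)\,dY .
\]
The chain rule gives
\begin{align*}
\delta\eta_{tt}&=D\eta\,W_{tt}+2D\eta_t\,W_t+D\eta_{tt}\,W,\\
\delta\big[\nabla(h+\Phi)\circ\eta\big]
&=\nabla(\delta h+\delta\Phi)\circ\eta+D\big[\nabla(h+\Phi)\circ\eta\big]W .
\end{align*}
Adding these and multiplying by $D\eta^T$, we find that
$D\eta^T\F'(\eta)[D\eta\,W]=\mathcal LW$, with
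\begin{equation}\label{lin}
\mathcal LW=gW_{tt}+B_1W_t+B_0W-\nabla(\kappa\D W)-\G W,
\end{equation}
$B_1=2D\eta^TD\eta_t$ and $B_0=D\eta^TD\F(\eta)$. This holds whether or not
$\eta$ is a solution. Note that $\D$ does not depend on $\eta$, and that $\G W$
is a gradient.

For an isolated star at rest we obtain $\mathcal N'(X)=L$, where
\[
LW=-\alpha^{-1}\nabla\D W-\G_0W,\qquad \G_0W=4\pi\T(\rho_0W).
\]
The operator $L$ annihilates constants and the fields with $\D W=0$. Its
symmetric form on $\V$ is
$\mathfrak a(W,Z)=\alpha^{-1}(\D W,\D Z)_*-\langle\G_0W,Z\rangle_\rho$.

\section{Elliptic estimates for a single star}
In this section $\Omega$ is one ball of radius $R$, and $r=|X|$.

\subsection{Recovering normal derivatives}
Regularity of the following type goes back to Baouendi and Goulaouic \cite{BG}.

\begin{proposition}\label{ell}
Let $b\ge0$ be an integer. If $W\in\V$ and $\D W\in H^b$, then
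$\|(I-\PP)W\|_b\lesssim\|\D W\|_b$. Moreover $\PP$ is bounded on $H^b$.
\end{proposition}

\begin{proof}
Let $f\in H^b$ with $(f,1)_*=0$, and let $\varphi$ solve
$\langle\nabla\varphi,\nabla\psi\rangle_\rho=-(f,\psi)_*$ for all $\psi$. Then
\begin{equation}\label{scal}
w\Delta\varphi+\alpha\nabla w\cdot\nabla\varphi=f,\qquad
\|\nabla\varphi\|_\rho\lesssim\|f\|_0 .
\end{equation}
We claim that $\|\nabla\varphi\|_b\lesssim\|f\|_b$. By density we may take $f$
to be a polynomial. Then $\varphi$ involves finitely many spherical harmonics.
It is smooth in the interior, and near the surface
\begin{equation}\label{ode}
\varphi_r=-\frac1{r^2w^\alpha}\int_r^R
\big(\tilde r^2w^{\alpha-1}f-w^\alpha\Delta_{S^2}\varphi\big)\,d\tilde r .
\end{equation}
In the variable $s=R-r$, and up to smooth factors, the two terms are given by
the operators
\[
A_0f(s)=\int_0^1\theta^{\alpha-1}f(\theta s)\,d\theta,\qquad
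A_1f(s)=s^{-\alpha}\int_0^s\tilde s^{\alpha}f(\tilde s)\,d\tilde s .
\]
By Minkowski's inequality $A_0$ is bounded on $H^i$ for $i\ge0$. Since
$(A_1f)'=f-\alpha\int_0^1\theta^\alpha f(\theta s)\,d\theta$, the operator
$A_1$ maps $H^{i-1}$ to $H^i$ for $i\ge1$. Starting from $\varphi\in L^2$ and
iterating \eqref{ode}, we see that $\varphi\in C^\infty(\overline\Omega)$.

Multiply \eqref{scal} by $X\cdot\nabla\varphi$ and integrate by parts. There is
no boundary term, and
\[
\int f\,X\cdot\nabla\varphi=(\alpha-1)\int rw'\varphi_r^2
+\frac12\int(w+rw')|\nabla\varphi|^2 .
\]
The first term on the right is nonpositive, and $w+rw'\le-c<0$ near the
surface. Together with the weighted bound in \eqref{scal}, this proves the
claim for $b=0$.

The generators $\bar\p$ of rotations commute with \eqref{scal}. So, on a collar
of the surface,
\[
\|\p_r^i\bar\p^{\,m}\varphi\|_{L^2}\lesssim\|f\|_b,\qquad 1\le i+m\le b+1,
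\]
holds for $i\le1$. For $i\ge2$, apply $\p_r^{i-1}\bar\p^{\,m}$ to \eqref{ode}.
The result is bounded by $\|f\|_b$ and by the norms of
$\p_r^{i'}\bar\p^{\,m+2}\varphi$ with $i'\le i-2$. Induction on $i$ and interior
regularity prove the claim.

By \eqref{ibp}, the first assertion is the case $f=\D W$. For the second, use
the ordinary Helmholtz decomposition $W=Y+\nabla\psi$, where $\dv Y=0$ and
$\|Y\|_b\lesssim\|W\|_b$. Then $\PP W=Y-\nabla\varphi$, where $\varphi$
corresponds to $f=\alpha\nabla w\cdot Y\in H^b$.
\end{proof}

\subsection{Linear stability}
The next lemma is a classical fact; see \cite{LZ} for a modern account. We
include the short proof.

\begin{lemma}\label{coer}
There is $c>0$ such that
$\mathfrak a(W,W)\ge c\|\D(W-\overline W)\|_*^2$ for all $W\in\V$.
\end{lemma}

\begin{proof}
We may assume that $\overline W=0$. Then $m=-w^{\alpha-1}\D W$ satisfies
$\int m=0$ and $\int Xm=0$, and
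\[
\mathfrak a(W,W)=Q(m):=\frac1\alpha\int w^{1-\alpha}m^2
-\iint\frac{m(X)m(Y)}{|X-Y|}.
\]
The second term is compact with respect to the first. It is therefore enough to
show that $Q(m)>0$ for $m\ne0$ under these constraints, in each space of
spherical harmonics of degree $\ell$.

In degree $\ell$ the Newtonian kernel is
$4\pi(2\ell+1)^{-1}r_<^\ell/r_>^{\ell+1}$. It is positive and strictly
decreasing in $\ell$. Differentiating $w+\Phi_0=\text{const}$ shows that
$\p_i\rho_0$ is a null vector of $Q$. It has degree one, and its radial part has
one sign. By the Perron--Frobenius theorem, $Q\ge0$ in degree one, with kernel
spanned by the $\p_i\rho_0$, and $Q>0$ in higher degrees. The constraint
$\int Xm=0$ excludes this kernel, since $\int X_l\p_i\rho_0=-M\delta_{il}$.

For radial $m$ put $\nu(r)=\int_{|X|<r}m$. Then
\[
Q(m)=\int_0^R\big(A\nu'^2-r^{-2}\nu^2\big)dr,\qquad
A=\frac{w^{1-\alpha}}{4\pi\alpha r^2}.
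\]
By \eqref{LE}, the positive function $\nu_0=r^3w^\alpha$ satisfies
\[
-(A\nu_0')'-r^{-2}\nu_0=-\frac1{4\pi}\Big(\frac3\alpha-1\Big)w'=:P>0 .
\]
Substituting $\nu=\nu_0\tilde\nu$ gives $Q(m)\ge\int P\nu_0^{-1}\nu^2dr$ when
$\nu$ has compact support in $(0,R)$. Such $m$ are dense among those with
$\int m=0$, and Fatou's lemma extends the inequality to all of them.
\end{proof}

\subsection{The equilibrium tide}\label{sec_tide}
\begin{lemma}\label{static}
If $\nabla f\in H^b$ has mean zero, there is a unique gradient field $W\in\V$
of mean zero with $LW=\nabla f$. It satisfies
$\|W\|_{b+1}\lesssim\|\nabla f\|_b$.
\end{lemma}

\begin{proof}
For gradient fields, \eqref{ibp} and \eqref{hardy} give
$\|W\|_\rho\lesssim\|\D W\|_*$. By Lemma~\ref{coer}, $\mathfrak a$ is thus
coercive on the gradients of mean zero in $\V$. The Lax--Milgram theorem gives
$W$ with $\mathfrak a(W,Z)=\langle\nabla f,Z\rangle_\rho$ for all $Z$ in that
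space. Both sides vanish when $Z$ is constant or $Z=\PP Z$, so the identity
holds for all smooth $Z$. Hence $\nabla\D W=-\alpha(\nabla f+\G_0W)$. Since
$\G_0$ has order zero, repeated use of Proposition~\ref{ell} gives the estimate.
\end{proof}

For a trace-free symmetric matrix $\E$, let $\tau[\E]$ be the solution of
$L\tau=-\E X$. The map $\E\mapsto\tau[\E]$ is linear and commutes with
rotations. By Schur's lemma there is a constant $\lambda$ such that
\begin{equation}\label{love}
\int\rho_0\,\big(X\otimes\tau[\E]+\tau[\E]\otimes X\big)\,dX=-\lambda\E .
\end{equation}
Contracting with $\E$ gives $\lambda|\E|^2=2\mathfrak a(\tau,\tau)$, so
$\lambda>0$.

\section{The approximate solution}
We write $f\in S^\sigma$ if $\|\p_t^af(t)\|_b\lesssim t^{-\sigma-a}$ on $I$, for
$a,b$ in any prescribed finite range. Since $3\beta\ge2$, induction using
\eqref{newton} and \eqref{adm} gives
$|\p_t^a(q_j-q_l)|\lesssim t^{-a}|q_j-q_l|$. Consequently
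\begin{equation}\label{symb}
D^iG(q_j-q_l+f)\in S^{(2+i)\beta}\quad\text{for }f\in S^0,\qquad
\mathsf H,\ \E_j(q)\in S^{3\beta}\subset S^2 .
\end{equation}

\begin{lemma}\label{jac}
Let $\sigma\ge1$ and let $f=f(t)\in S^{\sigma+2}$. The solution of
$z''-\mathsf Hz=f$ with $z(T_1)=z'(T_1)=0$ belongs to $S^\sigma$.
\end{lemma}

\begin{proof}
We have $z(t)=\int_t^{T_1}(s-t)(\mathsf Hz+f)\,ds$ and
\[
t^\sigma\int_t^\infty(s-t)s^{-\sigma-2}ds=\frac1{\sigma(\sigma+1)}\le\frac12 .
\]
So $n(t)=\sup_{s\ge t}s^\sigma|z(s)|$ satisfies
\[
n(t)\le C+\tfrac12n(t)+\int_t^{T_1}s\,(\|\mathsf H\|-s^{-2})_+\,n(s)\,ds .
\]
Gronwall's inequality and \eqref{adm} bound $n$. The derivatives of $z$ are then
estimated from the equation.
\end{proof}

\begin{proposition}\label{approx}
For every $K$ there is a map $\eta^{\rm app}=q+z+X+\xi$, with $z=z(t)$ and
$\overline\xi=0$, such that
\[
z\in S^{7\beta-2},\qquad \xi-\tau[\E(q)]\in S^{4\beta},\qquad
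\F(\eta^{\rm app})\in S^K .
\]
\end{proposition}

\begin{proof}
For $\eta=q+z+X+\xi$ with $z,\xi\in S^2$ and $\overline\xi=0$, we follow three
residuals. The first is $\F=\F(\eta)$. The second is its mean,
\[
\overline\F_j=q_j''+z_j''+\frac1{M_j}\sum_{l\ne j}
\iint\rho_0(X)\rho_0(Y)\,G\big(\eta_j(X)-\eta_l(Y)\big).
\]
The third measures the creation of vorticity:
\[
\omega=\PP(D\eta^T\F)=\PP(\xi_{tt}+D\xi^T\xi_{tt}).
\]
The last equality holds because $D\eta^T(\F-\eta_{tt})$ and $D\eta^T(q+z)''$
are gradients. Our induction hypothesis is
\begin{equation}\label{Hs}
\F\in S^\sigma,\qquad \overline\F\in S^{\sigma+2},\qquad\omega\in S^{\sigma+2}.
\end{equation}

\medskip\noindent{\bf The starting point.}
Take $z=\xi=0$. A spherical body attracts, and is attracted, like a point mass.
Hence $\overline\F=0$, $\omega=0$, and
\[
\F_j=\sum_{l\ne j}M_l\big[G(q_j-q_l+X)-G(q_j-q_l)\big]
\in\E_j(q)X+S^{4\beta}.
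\]
So \eqref{Hs} holds with $\sigma=3\beta$.

\medskip\noindent{\bf The corrections.}
Assume \eqref{Hs} with $\sigma\ge2$. Then
$\PP\F=\omega-\PP(D\xi^T\F)\in S^{\sigma+2}$. The field
$\nabla f=(I-\PP)\F-\overline\F$ has mean zero and differs from $\F$ by an
element of $S^{\sigma+2}$. Using Lemmas~\ref{jac} and \ref{static}, define
\[
\tilde z''-\mathsf H\tilde z=-\overline\F,\qquad
L\tilde\xi_1=-\nabla f,\qquad
\tilde\xi_2=-\int_t^{T_1}(s-t)\,\omega(s)\,ds .
\]
All three belong to $S^\sigma$. The field $\tilde\xi=\tilde\xi_1+\tilde\xi_2$
has mean zero and satisfies $L\tilde\xi=-\nabla f$ and
$\PP\tilde\xi_{tt}=-\omega$. Replace $(z,\xi)$ by $(z+\tilde z,\xi+\tilde\xi)$.

\medskip\noindent{\bf The new residuals.}
In \eqref{split}, the acceleration and the interaction change by elements of
$S^{\sigma+2}$. The term $\mathcal N$ changes by $L\tilde\xi$ modulo
$S^{\sigma+2}$. So the new $\F$ lies in $S^{\sigma+2}$. The new $\omega$ lies in
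$\omega+\PP\tilde\xi_{tt}+S^{\sigma+4}=S^{\sigma+4}$.

In the variation of $\overline\F$ we may freeze the argument of $DG$ at
$q_j-q_l$. By \eqref{symb} the error is in $S^{\sigma+4\beta}$. The contribution
of $\tilde\xi$ then vanishes, because its mean is zero. So the new
$\overline\F$ lies in
$\overline\F+\tilde z''-\mathsf H\tilde z+S^{\sigma+4\beta}=S^{\sigma+4\beta}$.

Thus \eqref{Hs} holds with $\sigma$ increased by $4\beta-2\in[\frac23,2]$, and
finitely many steps reach $\sigma\ge K$. In the first step $\tilde z=0$ and
$\tilde\xi\in\tau[\E(q)]+S^{4\beta}$. All later corrections belong to
$S^{7\beta-2}\subset S^{4\beta}$.
\end{proof}

\subsection{Prescribing the data}\label{sec_data}
Let $d$ be a large integer, to be chosen later, and set $n_*=25d$ and $K=100d$.
Suppose that the data at $t=T_1$ differ from those of $\eta^{\rm app}$ by
$(e_0,e_1)$, with $\|e_0\|_K+\|e_1\|_K\lesssim T_1^{-K}$. Put
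\[
\eta^\flat=\eta^{\rm app}+\chi(T_1-t)\sum_{a=0}^{n_*+2}\frac{(t-T_1)^a}{a!}\,e_a ,
\]
where $\chi$ is smooth, $\chi=1$ on $[0,\frac12]$, and $\chi=0$ on $[1,\infty)$.
The only time derivative in $\F$ is $\eta_{tt}$. The conditions
$\p_t^a\F(\eta^\flat)(T_1)=0$, $0\le a\le n_*$, therefore determine $e_{a+2}$
from $e_0,\dots,e_a$, at the cost of two space derivatives. By induction
$\|e_a\|_{K-a}\lesssim T_1^{-K}$. Hence, for $a,b\le n_*$,
\begin{equation}\label{flat}
\|\p_t^a(\eta^\flat-\eta^{\rm app})\|_b+\|\p_t^a\F(\eta^\flat)\|_b\lesssim t^{-K}.
\end{equation}

\section{The a priori estimates}

\subsection{The higher-order norms}
From now on, perturbations and residuals are extended by zero to $t>T_1$. For
$0\le n\le n_*$ define
\begin{equation}\label{norm}
\nn f_n=\max_{m+a+2b\le n}\ \sup_{t\ge T_0}\ t^m\|\p_t^af(t)\|_b ,
\end{equation}
where $m$, $a$ and $2b$ are nonnegative integers. As in \cite{CLS}, a space
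derivative counts as two time derivatives. Here a power of $t$ counts as one.
By \eqref{flat}, $\nn{\F(\eta^\flat)}_{n_*}\lesssim T_0^{-75d}$.

Let $\psi\in C_c^\infty(1,2)$ have integral one and vanishing moments of orders
$1,\dots,n_*$. Let $\Pi_\theta$ extend a function from each ball to $\R^3$,
truncate its Fourier transform to frequencies at most $\theta^2$, and restrict
the result to the ball. For $\theta\ge1$ put
\[
S_\theta f(t)=\chi(t/\theta)\int\psi(s)\,\Pi_\theta f(t+s/\theta)\,ds .
\]
This function is smooth and vanishes near $t=T_1$. Considering the three
operations one at a time, we obtain for $n\le n'$
\begin{equation}\label{smooth}
\nn{S_\theta f}_{n'}\lesssim\theta^{n'-n}\nn f_n,\qquad
\nn{f-S_\theta f}_n\lesssim\theta^{n-n'}\nn f_{n'} .
\end{equation}
Optimizing in $\theta$ gives the usual interpolation inequalities for
\eqref{norm}.

\subsection{Bounds on the coefficients}
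Let $\eta=\eta^\flat+v$, where $v$ is smooth and vanishes near $T_1$. Assume
$\nn v_{d_1}\le1$, and set $\mu_n=1+\nn v_{n+d_1}$. Here $d_1$ is an absolute
constant, which we enlarge finitely many times in this subsection. Interpolation
gives $\mu_i\mu_j\lesssim\mu_{i+j}$. We write $c\in\mathcal C^\sigma$ if
\[
t^\sigma\|\p_t^a\nabla^bc\|_{L^\infty}\lesssim\mu_{a+2b}.
\]
These classes multiply, and $\mathcal C^0$ is preserved by smooth functions. For
$c\in\mathcal C^\sigma$ and integer $b$, Leibniz's rule gives
\begin{equation}\label{leib}
\|\p_t^a(cW)\|_b\lesssim t^{-\sigma}\sum_{a'\le a,\ b'\le b}
\mu_{a-a'+2(b-b')}\|\p_t^{a'}W\|_{b'} .
\end{equation}

\begin{lemma}\label{coef}
We have
\[
g-I,\ \kappa-\alpha^{-1}\in\mathcal C^2,\qquad
g_t,\ \kappa_t,\ B_1\in\mathcal C^3,\qquad
g_{tt},\ \p_tB_1,\ B_0\in\mathcal C^4 .
\]
The operator $\G_1=\G-\G_0$ obeys \eqref{leib} with $\sigma=2$, in place of
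multiplication by $c$. It also obeys
$\|(\p_t^a\G_1)W\|_\rho\lesssim t^{-2}\mu_a\|W\|_\rho$. For $d\ge d_1$,
\begin{equation}\label{tameF}
\nn{\F(\eta)}_n\lesssim1+\nn v_{n+d}\qquad(n\le24d),
\end{equation}
and, if $\nn v_{2d}\le1$,
\begin{equation}\label{quad}
\nn{\F'(\eta)\dot v}_d\lesssim\nn{\dot v}_{2d},\qquad
\nn{\F''(\eta)(\dot v,\dot v)}_d\lesssim\nn{\dot v}_{2d}^2 .
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $g$, $\kappa$ and $B_1$ follow from $D\eta^{\rm app}-I\in S^2$,
from \eqref{flat}, and from Sobolev's inequality applied to $v$. In the same
way $Jg^{-1}-I\in\mathcal C^2$ on $\R^3$. The first identity in \eqref{res} gives
\[
\|\RR Z\|_{\mathcal H^b}\lesssim\|Z\|_{\mathcal H^b}
+T_0^{-2}\|\RR Z\|_{\mathcal H^b}
+\sum_{b'<b}\mu_{2(b-b')}\|\RR Z\|_{\mathcal H^{b'}} .
\]
We absorb the middle term, as in Section~\ref{sec_abs}, and use induction on
$b$. Time derivatives of $\RR$ are computed from the second identity in
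\eqref{res}. It follows that $\RR$ obeys \eqref{leib} on the spaces
$\mathcal H^b$ with $\sigma=0$, and that $\RR-\T$ does so with $\sigma=2$. The
interaction part of $\G$ has a smooth kernel, which is of class $\mathcal C^2$
by \eqref{symb}. This proves the bounds on $\G_1$. The weighted bound follows
from the case $b=0$, because $\G_1$ acts on $\rho_0W$.

By \eqref{split} and \eqref{res}, $\F'(\eta)\dot v$ is a finite sum of terms of
the following kind. One takes a derivative of $\dot v$ of order at most two, and
applies to it multiplications by $\mathcal C^0$ functions, the operator $\RR$,
and integral operators with $\mathcal C^0$ kernels. The same is true of $\F''$,
with two such factors. This gives \eqref{quad}. Finally,
\[
\F(\eta)=\F(\eta^\flat)+\int_0^1\F'(\eta^\flat+sv)v\,ds .
\]
We place the power of $t$ on the last factor $v$, and use \eqref{leib},
\eqref{flat} and interpolation. This gives \eqref{tameF} and
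$B_0\in\mathcal C^4$.
\end{proof}

\subsection{The structure of the estimates}
Our aim is the following bound, in which the loss is independent of $n$.

\begin{proposition}\label{inverse}
There is $d_0$, depending only on $\alpha$, the masses and $C_0$, with the
following property. If $d\ge d_0$, $T_0$ is large and $\nn v_d\le1$, then for
every $F$ with $\nn F_{24d}<\infty$ the equation $\F'(\eta)\dot v=F$ has a
solution such that
\[
\nn{\dot v}_n\lesssim\nn F_{n+d}+(1+\nn v_{n+d})\nn F_d\qquad(0\le n\le23d).
\]
\end{proposition}

By \eqref{leib}, multiplication by $D\eta$ or $D\eta^T$ preserves estimates of
this form, with a fixed increase of the loss. It is therefore enough to solve
$\mathcal LW=F$, with $W=0$ for $t\ge T_1$. We first estimate the time
derivatives of $W$ in $\V$. Then we recover the space derivatives one at a time.

\subsection{Energy estimates}
Define
\[
e[W]=\|W_t\|_\rho+\|\D(W-\overline W)\|_*+t^{-1}\|W\|_\rho .
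\]
Note that $\|\D W\|_*\lesssim\|\D(W-\overline W)\|_*+\|W\|_\rho\lesssim t\,e[W]$.

\begin{lemma}\label{energy}
There is an integer $m_0$, independent of $d$, with the following property.
Suppose that $\mathcal LW=F+\nabla f$, where $\nabla f$ is interpreted by
\eqref{ibp}, and that $W$, $W_t$ and $f$ vanish at $T_1$. Then, for $m\ge m_0$,
\[
\sup_I t^me[W]\lesssim\sup_I t^{m+1}\|F\|_\rho+\sup_I t^{m+2}\|f_t\|_* .
\]
\end{lemma}

\begin{proof}
Let
\[
E=\langle gW_t,W_t\rangle_\rho+\mathfrak a(W,W)
+\big((\kappa-\alpha^{-1})\D W,\D W\big)_*+C_1t^{-2}\|W\|_\rho^2 .
\]
The third term is at most
$Ct^{-2}\big(\|\D(W-\overline W)\|_*^2+\|W\|_\rho^2\big)$ in absolute value. By
Lemma~\ref{coer}, $E$ is comparable to $e^2$ if $C_1$ and $T_0$ are large. Pair
the equation with $W_t$ in $L^2_\rho$ to obtain
\[
E'=2\langle F,W_t\rangle_\rho-2(f,\D W_t)_*+O(t^{-1}e^2).
\]
Indeed, by Lemma~\ref{coef} the remaining terms are bounded by
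\[
t^{-3}\big(\|W_t\|_\rho^2+\|\D W\|_*^2+\|W\|_\rho^2\big)
+t^{-2}\|W\|_\rho\|W_t\|_\rho .
\]
Integrate from $t$ to $T_1$, moving the time derivative from $\D W_t$ to $f$.
Let $A$ and $B$ be the left and right sides of the asserted inequality. Then
$\|f\|_*\le Bt^{-m-1}$, and we find
\[
A^2\le\frac{C_2}{m}A^2+CAB .
\]
It suffices to take $m_0\ge2C_2$.

The constant $C_2$ involves only the lowest-order bounds of Lemma~\ref{coef}.
The first correction in Proposition~\ref{approx} does not depend on $K$. The
later corrections, and $\eta^\flat-\eta^{\rm app}$, contribute $O(T_0^{-2/3})$
to these bounds. So $C_2$ is independent of $d$ once $T_0$ is large.
\end{proof}

Set $d_2=m_0+3$ and $\Theta_n=\nn F_{n+d_2}+\mu_n\nn F_{d_2}$. By interpolation
and Young's inequality,
\begin{equation}\label{theta}
\mu_i\Theta_{n-i}\lesssim\Theta_n\qquad(0\le i\le n).
\end{equation}

\begin{proposition}\label{time}
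The equation $\mathcal LW=F$ has a weak solution in $\V$, vanishing for
$t\ge T_1$, such that
\[
\sup_I t^m\big(\|\p_t^aW\|_\rho+\|\D\p_t^aW\|_*\big)\lesssim\Theta_{m+a}.
\]
\end{proposition}

\begin{proof}
We use Galerkin approximations in a time-independent basis of $\V$, with zero
data at $T_1$. Lemma~\ref{energy} and the computation below apply to them, and
the bounds pass to a weak limit. Write $W^a=\p_t^aW$ and $e_a=e[W^a]$. Since
$\D$ and $\G_0$ do not depend on time, $\mathcal LW^a=F_a+\nabla f_a$, where
\begin{align*}
f_a&=\sum_{i=1}^a\binom ai(\p_t^i\kappa)\D W^{a-i},\\
F_a&=\p_t^aF-\sum_{i=1}^a\binom ai\Big[(\p_t^ig)W^{a-i+2}
+(\p_t^iB_1)W^{a-i+1}+\big(\p_t^i(B_0-\G_1)\big)W^{a-i}\Big].
\end{align*}
For $a\ge1$ we have $\|W^a\|_\rho\le e_{a-1}$, and so
$\|\D W^a\|_*\lesssim e_a+e_{a-1}$. Lemma~\ref{coef} then gives
\[
t\|F_a\|_\rho+t^2\|\p_tf_a\|_*\lesssim
t\|\p_t^aF\|_\rho+t^{-1}e_a+\sum_{i=1}^a\mu_ie_{a-i}.
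\]
The term $t^{-1}e_a$ comes from $g_tW^{a+1}$ and $\kappa_t\D W^a$, and is
absorbed when $T_0$ is large. Apply Lemma~\ref{energy} with the weight
$t^{m+m_0+1}$. Induction on $a$ and \eqref{theta} yield
$\sup t^{m+m_0+1}e_a\lesssim\Theta_{m+a}$, which implies the assertion.
\end{proof}

\subsection{The vorticity equation}
The last two terms of \eqref{lin} are gradients. Testing the equation with
smooth fields in the range of $\PP$ therefore gives
\[
\PP\big[(gW)_{tt}+(B_2W)_t+B_3W-F\big]=0,
\]
where $B_2=B_1-2g_t\in\mathcal C^3$ and $B_3=B_0-g_{tt}-\p_tB_2\in\mathcal C^4$.
Let $\mathcal If(t)=-\int_t^{T_1}f$. Integrating twice, we obtain
\begin{equation}\label{vort}
W+\PP\mathcal SW=(I-\PP)W+\PP\mathcal I^2F,
\end{equation}
where $\mathcal SW=(g-I)W+\mathcal I(B_2W)+\mathcal I^2(B_3W)$. Each of the
three terms of $\mathcal S$ gains a factor $t^{-2}$.

\subsection{Elliptic-type estimates for space derivatives}
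\begin{proof}[Proof of Proposition~\ref{inverse}]
In this proof only, let $\|\cdot\|_{-1}$ stand for $\|\cdot\|_\rho$. We show by
induction on the integer $b\ge-1$ that
\begin{equation}\label{ind}
\sup_I t^m\|\p_t^aW\|_b\lesssim\Theta_{m+a+2b+2}.
\end{equation}
The case $b=-1$ is contained in Proposition~\ref{time}. Let $b\ge0$ and put
$f=\kappa\D W$. In the sense of distributions,
\[
\nabla f=gW_{tt}+B_1W_t+B_0W-\G W-F .
\]
The right side contains two more time derivatives of $W$, but no space
derivative. The induction hypothesis, Lemma~\ref{coef} and \eqref{theta} bound
$t^m\|\p_t^a\nabla f\|_{b-1}$ by $\Theta_{m+a+2b+2}$. Proposition~\ref{time}
bounds $t^m\|\p_t^af\|_*$. Using \eqref{hardy} when $b=0$, we conclude that
$t^m\|\p_t^af\|_b\lesssim\Theta_{m+a+2b+2}$. By \eqref{leib}, the same bound
holds for $\D W=f/\kappa$. By Proposition~\ref{ell}, it holds for $(I-\PP)W$,
and hence for the whole right side of \eqref{vort}.

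Let $N_{a,b}$ denote the left side of \eqref{ind}. Apply $\p_t^a$ to
\eqref{vort}, and use \eqref{leib} and the boundedness of $\PP$ on $H^b$:
\[
N_{a,b}\lesssim\Theta_{m+a+2b+2}+T_0^{-2}N_{a,b}
+\sum_{\substack{a'\le a,\ 0\le b'\le b\\(a',b')\ne(a,b)}}
\mu_{a-a'+2(b-b')}N_{a',b'} .
\]
The quantity $N_{a,b}$ is finite. Indeed, $I+\PP\mathcal S$ is invertible on
$L^\infty(I;L^2_\rho)$, and by Section~\ref{sec_abs} it is also invertible on
$L^\infty(I;H^b)$. This settles $a=0$. For $a\ge1$ the same argument applies to
the operator $I+\PP(g-I)$ acting on $\p_t^aW$. We may therefore absorb the
second term. Induction on $a$ and \eqref{theta} give \eqref{ind}.

Rounding half-integer values of $b$ upward, we obtain
$\nn W_n\lesssim\Theta_{n+3}$. Since $d_1$ and $d_2$ are independent of $d$,
the proposition follows.
\end{proof}

\section{Proof of the main result}\label{sec_end}

\subsection{The iteration}
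Fix $d\ge\max(d_0,d_1,3k+10)$, and then $n_*$ and $K$ as in
Section~\ref{sec_data}. Let $\theta_{i+1}=\theta_i^{3/2}$ and $v_0=0$. Given
$v_i$, use Proposition~\ref{inverse} to solve
\[
\F'(\eta^\flat+v_i)\dot v_i=\F(\eta^\flat+v_i),
\qquad\text{and set}\quad v_{i+1}=v_i-S_{\theta_i}\dot v_i .
\]
Each $v_i$ is smooth and vanishes near $T_1$, so each residual vanishes to order
$n_*$ there. Put $\epsilon_i=\nn{\F(\eta^\flat+v_i)}_d$ and
$A_i=1+\nn{v_i}_{25d}$. We claim that
\begin{equation}\label{NM}
\epsilon_i\le\theta_i^{-10d},\qquad A_i\le\theta_i^{5d},\qquad
\nn{v_i}_{2d}\le1 .
\end{equation}
Assume this up to the index $i$. By Proposition~\ref{inverse} and
\eqref{tameF}, $\nn{\dot v_i}_0\lesssim\epsilon_i$ and
$\nn{\dot v_i}_{23d}\lesssim A_i$. Then \eqref{smooth} gives
\[
\nn{v_{i+1}-v_i}_{2d}\lesssim\theta_i^{-8d},\qquad
A_{i+1}\lesssim\theta_i^{7d},\qquad
\nn{(I-S_{\theta_i})\dot v_i}_{2d}\lesssim\theta_i^{-16d}.
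\]
If $\theta_0$ is large, the increments sum to at most one. Taylor's formula and
\eqref{quad} then yield
\[
\epsilon_{i+1}\lesssim\nn{(I-S_{\theta_i})\dot v_i}_{2d}
+\nn{v_{i+1}-v_i}_{2d}^2\lesssim\theta_i^{-16d}.
\]
Since $\theta_{i+1}^{-10d}=\theta_i^{-15d}$ and
$\theta_{i+1}^{5d}=\theta_i^{15d/2}$, the induction closes for a large
$\theta_0$ that does not depend on $T_0$ or $T_1$. It starts because
$\epsilon_0\lesssim T_0^{-75d}$.

Thus $v_i$ converges in $\nn\cdot_{2d}$ to a limit $v$ with $\nn v_{2d}\le1$.
The map $\eta=\eta^\flat+v$ solves \eqref{lag} and takes the prescribed data at
$T_1$. By Sobolev's inequality, $|\p_t^a\nabla^bv|\lesssim t^{-d}$ for
$a,b\le k+1$. Proposition~\ref{approx} and \eqref{flat} now give \eqref{est1}
and \eqref{est2}, with $k+1$ in place of $k$. The maps $\eta_j-q_j$ are
$C^1$-close to the identity on a ball, so they are diffeomorphisms. Their
translates by $q_j$ have disjoint images, by \eqref{adm}.

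If $I=[T_0,\infty)$, we apply this result on $[T_0,T_1]$ and let
$T_1\to\infty$. The bounds are uniform in $T_1$. By the Arzel\`a--Ascoli
theorem, a subsequence converges on compact time intervals, with $k$ derivatives
in each of $t$ and $X$. The limit solves \eqref{lag} and satisfies \eqref{est1}
and \eqref{est2}.

\subsection{The law of motion}
Write $\eta_j=c_j+X+\xi_j$. Then $\overline\xi_j=0$ and $\xi_j=O(t^{-3\beta})$.
Taking the mean of \eqref{split}, we get
\[
M_jc_j''=-\sum_{l\ne j}\iint\rho_0(X)\rho_0(Y)\,
G\big(c_j-c_l+X-Y+\xi_j(X)-\xi_l(Y)\big).
\]
For $\xi=0$ the right side is exactly $-\nabla_{c_j}V(c)$. The terms quadratic
in $\xi$ are $O(t^{-10\beta})$. In the linear term we expand $DG$ to first order
in $X-Y$, with error $O(t^{-8\beta})$. Since $X$ and $\xi$ have mean zero, what
remains is
\[
-\sum_{l\ne j}D^2G(c_j-c_l):\Big(M_l\int\rho_0\,X\otimes\xi_j
+M_j\int\rho_0\,Y\otimes\xi_l\Big).
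\]
The tensor $D^2G$ is symmetric and of size $O(t^{-4\beta})$. By \eqref{est1},
\eqref{est2} and \eqref{love}, the last expression equals
\[
\frac12\sum_{l\ne j}D^2G(c_j-c_l):
\big(M_l\lambda_j\E_j(c)+M_j\lambda_l\E_l(c)\big)+O(t^{-8\beta}).
\]
As $DG$ is even, the sum is $\frac14\nabla_{c_j}\sum_l\lambda_l|\E_l(c)|^2$.
This proves \eqref{law} and completes the proof of Theorem~\ref{main}.\qed

\subsection{Proof of the corollaries}
Along a hyperbolic motion the mutual distances are comparable to $t$, the
velocities are bounded, and $\|\mathsf H\|=O(t^{-3})$. So \eqref{adm} holds with
$\beta=1$ and a fixed $C_0$, for all large $T_0$. Along a parabolic two-body
motion,
\[
|q_1-q_2|^3\sim\tfrac92(M_1+M_2)t^2,\qquad |q_1'-q_2'|=O(t^{-1/3}),
\]
and $\|\mathsf H\|=2(M_1+M_2)|q_1-q_2|^{-3}\sim\frac49t^{-2}$. So \eqref{adm}
holds with $\beta=\frac23$. In both cases
$\eta_j-q_j-X=O(t^{-3\beta})$ in $C^1$. Since $\rho_{0,j}$ is Lipschitz on
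$\R^3$, Corollary~\ref{cor1} follows.

For Corollary~\ref{cor2}, take
\[
T_0=T\varepsilon^{-3/2},\qquad T_1=2T_0,\qquad
q(t)=\varepsilon^{-1}y(2T-\varepsilon^{3/2}t).
\]
This solves \eqref{newton}, and it is admissible with $\beta=\frac23$ and with
$C_0$ independent of $\varepsilon$. Let $(\rho,u)$ be a solution given by
Theorem~\ref{main}. For $s\in[0,T]$ put $t=\varepsilon^{-3/2}(2T-s)$ and
\[
\rho^\varepsilon(s,x)=\varepsilon^{-3}\rho(t,x/\varepsilon),\qquad
u^\varepsilon(s,x)=-\varepsilon^{-1/2}u(t,x/\varepsilon).
\]
This pair solves \eqref{EP} with the pressure multiplied by
$\varepsilon^{3\gamma-4}$. The time $s=0$ corresponds to $t=T_1$, where the data
range over a ball. Lengths are multiplied by $\varepsilon$ and forces by
$\varepsilon^{-2}$. The errors $t^{-8/3}\sim\varepsilon^4$ in \eqref{est1} and
$t^{-16/3}\sim\varepsilon^8$ in \eqref{law} thus become $O(\varepsilon^5)$ and
$O(\varepsilon^6)$.\qed

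\end{document}
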